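# Loop-erased random walk: the Cauchy case

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the growth exponent of the loop-erasure of the random walk on $\mathbb Z$ whose jump probabilities are proportional to $1/x^2$. Its value is $(\sqrt{17}-3)/2$. We obtain it from a closed formula for the generating function of the mean length of the loop-erased path. The same method gives the exact non-intersection probability of any number $k$ of loop-erased walks. The proof shows that $k$ disjoint paths have the same weight as a single determinant with a parameter $\lambda$, where $\lambda(\lambda+1)=2k$.

**Contents.** 1. Introduction. 2. Preliminaries. 3. Stars as determinants. 4. The exact formula. 5. Exit from an interval. 6. Remarks.

## 1 Introduction

Loop-erased random walk, introduced by Lawler [La], is the self-avoiding path obtained by removing the loops of a random walk in the order in which they appear. Its basic parameter is the *growth exponent*: the number $\beta$ such that the loop-erasure of a walk run to distance $R$ has mean length $R^{\beta+o(1)}$. For simple random walk in four or more dimensions, erasing loops does not change the exponent. In the plane, Kenyon [Ke] proved that $\beta=5/4$, and Masson [Ma] extended this to a class of walks with bounded steps. In three dimensions the exponent exists [Sh] and is numerically close to $1.624$ [Wi], but its value is unknown.

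The same question arises for walks on $\mathbb Z^d$ whose jump probabilities decay like $|x|^{-d-\sigma}$. Xiao, Pan, Fan and Deng [XPFD] recently studied it by simulation. They find the exponent $\sigma$ of the unerased walk when $\sigma<d/2$, the nearest-neighbour exponent when $\sigma>2$, and a nontrivial exponent depending on $\sigma$ in between. We have found no exact value in the literature, proved or conjectured, in this intermediate range.

Here we solve the problem for the Cauchy walk, which has $d=\sigma=1$. Let $S$ be the random walk on $\mathbb Z$ started from $0$ with step distribution
$$p(x)=\frac{3}{\pi^2x^2}\quad(x\ne0),\qquad p(0)=0 .$$
Like planar simple random walk, it is recurrent and has a logarithmic Green function. Let $L_n$ be the number of vertices of the loop-erasure $\operatorname{LE}(S[0,n])$, and put
$$\beta=\frac{\sqrt{17}-3}{2}=0.56155\ldots$$
For $0<s<1$, define $\theta>0$ by
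$$\tanh^2\theta=\frac{3s}{2+s}. \tag{1.1}$$

We prove the following results.

1. The mean length has the generating function
$$\sum_{n\ge0}s^n\,\mathbf E[L_n]=\frac1{12s}\left(\frac{\cosh(\sqrt{17}\,\theta)}{\cosh\theta}-1\right).$$

2. As $n\to\infty$,
$$\mathbf E[L_n]=\frac{(6n)^\beta}{2\,\Gamma(1+\beta)}\bigl(1+O(1/n)\bigr).$$

3. If the walk is stopped on leaving $[-R,R]$, the mean length of its loop-erasure lies between $cR^\beta$ and $CR^\beta(\log R)^C$. The growth exponent is therefore $\beta$.

4. Take $k$ independent copies $S^1,\dots,S^k$ of $S$, with independent lifetimes $T_j$ of law $\mathbf P[T_j=n]=(1-s)s^n$, $n\ge0$. Let $\mathrm{Es}_k(s)$ be the probability that $S^j[1,T_j]$ is disjoint from $\operatorname{LE}(S^i[0,T_i])$ for all $i<j$. Then
$$\mathrm{Es}_k(s)=\frac{(1-s)^k}{6ks}\left(\frac{\cosh(\sqrt{8k+1}\,\theta)}{\cosh\theta}-1\right).$$
In particular, the $k$-path non-intersection exponent is $k-(\sqrt{8k+1}-1)/2$.

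The main step is an identity on finite sets. It expresses the weight of $k$ disjoint loop-erased paths as a determinant depending on a real parameter $\lambda$ with $\lambda(\lambda+1)/2=k$. When $\lambda$ is an integer, so that $k=1,3,6,10,\dots$, this determinant can be evaluated by successive rank-one perturbations. Each Taylor coefficient in $s$ is a polynomial in $k$, so these values determine all the others. The length of the path corresponds to $k=2$, which accounts for the irrational exponent.

Several ideas behind the identity are known in other settings. Lawler, Schramm and Werner [LSW] identified differently constructed random hulls by showing that their laws depend only on one additive exponent. Friedrich and Werner [FW] expressed this through the Ward identities of [BPZ], and our recursion (3.3) is such an identity. Expansions of Virasoro correlation functions in cycles with inverse-square weights appear in [HT]. The relation between $\lambda$ and $k$ is the formula for the weight of a twist field at central charge $-2$; see [Ka]. We prove the algebraic statements directly and use no result of conformal field theory.

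Section 2 fixes notation and recalls the standard facts that we use. The determinant identity is proved in Section 3. Section 4 contains the proofs of results 1, 2 and 4, and Section 5 that of result 3. We end with some checks and open questions.

## 2 Preliminaries

The letters $c$ and $C$ denote positive constants that may change from line to line. For an integer $r\ge1$, put $I_r=[-r,r]\cap\mathbb Z$ and $\tau_r=\min\{n:S_n\notin I_r\}$.

**Paths.** A path is a finite sequence $\omega=(\omega_0,\dots,\omega_n)$ of integers. Its length is $|\omega|=n\ge0$. For $0<s\le1$, its weight is
$$p_s(\omega)=s^n\prod_{j=1}^np(\omega_j-\omega_{j-1}).$$
We use the same symbol for a path and its set of vertices. We say that $\omega$ *avoids* $A$ if $\omega_j\notin A$ for all $j\ge1$; the starting point is exempt. A loop is a path $\ell$ with $|\ell|\ge1$ that ends where it starts.

**Loop factors.** Let $V\subset\mathbb Z$, and assume that $s<1$ or that $V$ is finite. For finite $A\subset V$, put
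$$F_V(A)=\exp\Biggl(\ \sum_{\text{loops }\ell\subset V,\ \ell\cap A\ne\emptyset}\frac{p_s(\ell)}{|\ell|}\Biggr). \tag{2.1}$$
The dependence on $s$ is left implicit. For disjoint $A$ and $A'$ we have $F_V(A\cup A')=F_V(A)F_{V\setminus A}(A')$.

We use two standard identities [LL, Chapter 9]. First, for every self-avoiding path $\gamma$ in $V$,
$$\sum_{\omega\subset V:\ \operatorname{LE}(\omega)=\gamma}p_s(\omega)=p_s(\gamma)F_V(\gamma). \tag{2.2}$$
Second, if $V$ is finite and $P(x,y)=p(y-x)$, then
$$F_V(A)=\frac{\det(1-sP)_{V\setminus A}}{\det(1-sP)_V}, \tag{2.3}$$
where the subscript is the index set of the matrix.

Suppose that $z\in A$ and that $\gamma$ is a self-avoiding path in $V$ that starts at $z$ and avoids $A$. Applying (2.2) in $V\setminus A$ after the first step gives
$$\sum_{\substack{\omega\subset V \text{ avoiding }A\\ \operatorname{LE}(\omega)=\gamma}}p_s(\omega)=p_s(\gamma)\,\frac{F_V(A\cup\gamma)}{F_V(A)}. \tag{2.4}$$

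**Stars.** A *$k$-star* is an ordered $k$-tuple of self-avoiding paths from $0$, any two of which meet only at $0$. Paths of length zero are allowed. For $0\in V$, put
$$Z_k(s,V)=\sum_{k\text{-stars in }V}p_s(\gamma_1)\cdots p_s(\gamma_k)\,F_V(\gamma_1\cup\dots\cup\gamma_k),$$
and write $Z_k(s)=Z_k(s,\mathbb Z)$.

By (2.2) and (2.4), $Z_k(s,V)$ is the total weight of the $k$-tuples of paths $\omega^1,\dots,\omega^k$ in $V$ from $0$ such that $\omega^j$ avoids $\operatorname{LE}(\omega^i)$ whenever $i<j$. Hence
$$\mathrm{Es}_k(s)=(1-s)^kZ_k(s),\qquad Z_1(s)=\frac1{1-s}. \tag{2.5}$$
It also follows that $Z_k(s,V)$ is a power series in $s$ with nonnegative coefficients. These increase to the coefficients of $Z_k(s)$ as $V\uparrow\mathbb Z$.

Reversing the first path of a $2$-star gives a self-avoiding path through $0$. So, by (2.2),
$$Z_2(s,V)=\sum_{\omega\subset V}p_s(\omega)\,1_{\{0\in\operatorname{LE}(\omega)\}},$$
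where both endpoints of $\omega$ are free. Translate $\omega$ so that it starts at $0$, and record the image of $0$ as a marked vertex of its loop-erasure. This gives
$$Z_2(s)=\sum_{n\ge0}s^n\,\mathbf E[L_n] \tag{2.6}$$
and, for $0<s\le1$,
$$Z_2(s,I_{2r})\le\sum_{n\ge0}\mathbf E[L_n;\,n<\tau_{4r}]. \tag{2.7}$$

**Heat kernel.** In Section 5 we use the following case of the estimates of Bass and Levin [BL]:
$$c\min\Bigl(\frac1t,\frac t{x^2}\Bigr)\le\mathbf P[S_t=x]\le C\min\Bigl(\frac1t,\frac t{x^2}\Bigr),\qquad x\in\mathbb Z. \tag{2.8}$$
The upper bound holds for $t\ge1$ and the lower bound for $t\ge2$.

## 3 Stars as determinants

For real $\lambda$, put $h=h(\lambda)=\lambda(\lambda+1)/2$. For nonzero $x$ and $y$, define
$$K_\lambda(x,y)=\frac1{(x-y)^2}-\frac{\lambda}{y(x-y)}\quad(x\ne y),\qquad K_\lambda(x,x)=-\frac h{x^2}.$$
Writing $x/y=1+(x-y)/y$, one checks that
$$\frac xy\,K_{\lambda+1}(x,y)=K_\lambda(x,y)-\frac{\lambda+1}{y^2}. \tag{3.1}$$
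This also holds for $x=y$, because $h(\lambda+1)=h(\lambda)+\lambda+1$. We set $w=3s/\pi^2$, so that $wK_0=sP$ on $\mathbb Z\setminus\{0\}$.

**Proposition 3.1.** *Let $U\subset\mathbb Z\setminus\{0\}$ be finite, and let $V=U\cup\{0\}$. If $\lambda$ is real and $k=h(\lambda)$ is a positive integer, then*
$$Z_k(s,V)=\frac{\det(1-wK_\lambda)_U}{\det(1-sP)_V}.$$

The proof rests on a cancellation among cycles. For a nonempty finite set $B$ of nonzero numbers, let
$$Q_\lambda(B)=\sum_\sigma\prod_{x\in B}K_\lambda(x,\sigma(x)),$$
where $\sigma$ runs over the permutations of $B$ that consist of a single cycle.

**Lemma 3.2.** *For every $B$ and $\lambda$,*
$$Q_\lambda(B)=(1-h)\,Q_0(B)+h\,Q_1(B). \tag{3.2}$$

**Proof.** For sets with one or two elements,
$$Q_\lambda(\{x\})=-\frac h{x^2},\qquad Q_\lambda(\{x,y\})=\frac1{(x-y)^4}-\frac{2h}{xy(x-y)^2},$$
and (3.2) holds. Now regard the elements of $B$ as variables. We claim that, for $|B|\ge2$,
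$$Q_\lambda(B\cup\{x\})=\sum_{y\in B}\left[\frac2{(x-y)^2}+\Bigl(\frac1{x-y}-\frac1x\Bigr)\partial_y\right]Q_\lambda(B). \tag{3.3}$$
This recursion is linear and its coefficients do not involve $\lambda$. It therefore implies (3.2) by induction.

Both sides of (3.3) are rational functions of $x$. We first compare their principal parts at a point $y\in B$. On the left, only cycles in which $x$ and $y$ are neighbours are singular there. These cycles come in pairs: take a cycle of $B$, containing the steps $a\to y\to b$, and insert $x$ just before or just after $y$. Here $a,b\ne y$, and $a=b$ is allowed. Up to factors that involve neither $x$ nor $y$, the pair contributes
$$K_\lambda(a,x)K_\lambda(x,y)K_\lambda(y,b)+K_\lambda(a,y)K_\lambda(y,x)K_\lambda(x,b).$$
With $\delta=x-y\to0$, we have
$$K_\lambda(x,y)=\frac1{\delta^2}-\frac\lambda{y\delta},\qquad K_\lambda(y,x)=\frac1{\delta^2}+\frac\lambda{y\delta}+O(1).$$
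The singular contributions of the two terms $\lambda/(y\delta)$ cancel. The pair therefore contributes
$$\Bigl(\frac2{\delta^2}+\frac1\delta\,\partial_y\Bigr)\bigl[K_\lambda(a,y)K_\lambda(y,b)\bigr]+O(1).$$
Summing over the cycles of $B$ shows that the two sides of (3.3) have the same principal part at $y$.

In each term on the left, $x$ occurs only in a product $K_\lambda(a,x)K_\lambda(x,b)$. This product has at most a simple pole at $0$, and is $O(x^{-3})$ at infinity. The right side has at most a simple pole at $0$, and is $O(x^{-2})$ at infinity. The difference of the two sides is thus a multiple of $1/x$ that is $O(x^{-2})$, so it vanishes. ∎

**Proof of Proposition 3.1.** Introduce variables $w_x$ for $x\in U$. Let $W$ be the diagonal matrix with these entries, and put $D_\lambda=\det(1-WK_\lambda)_U$. We compute in the commutative algebra defined by the relations $w_x^2=0$.

Decomposing permutations into cycles gives, in this algebra,
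$$D_\lambda=\exp\Bigl(-\sum_{\emptyset\ne B\subset U}Q_\lambda(B)\prod_{x\in B}w_x\Bigr).$$
Lemma 3.2 therefore yields
$$D_\lambda=D_0\,(D_1/D_0)^k. \tag{3.4}$$

By (3.1), $K_1$ is conjugate by a diagonal matrix to $K_0-\mathbf 1v^T$, where $\mathbf 1$ is the constant vector and $v(y)=y^{-2}$. The formula for a rank-one perturbation of a determinant gives
$$\frac{D_1}{D_0}=1+v^T(1-WK_0)^{-1}W\mathbf 1=\sum_\gamma\ \prod_{j=1}^{|\gamma|}\frac{w_{\gamma_j}}{(\gamma_j-\gamma_{j-1})^2}.$$
The last sum is over self-avoiding paths in $V$ from $0$. The terms of the geometric series that repeat a vertex vanish in the algebra.

Write $\operatorname{wt}(\gamma)$ for the summand, and substitute in (3.4). Again every term that uses a vertex twice vanishes, and we obtain
$$D_\lambda=\sum_{k\text{-stars in }V}\operatorname{wt}(\gamma_1)\cdots\operatorname{wt}(\gamma_k)\,\det(1-WK_0)_{U\setminus(\gamma_1\cup\dots\cup\gamma_k)}.$$
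Both sides have degree at most one in each variable, so this is also an identity of ordinary polynomials. Set every $w_x$ equal to $w$, divide by $\det(1-sP)_V$, and use (2.3). ∎

**Corollary 3.3.** *For each $n\ge0$, the coefficient of $s^n$ in $Z_k(s)$ is a polynomial in $k$ of degree at most $n$.*

**Proof.** By Lemma 3.2, a principal minor of $K_\lambda$ of order $m$ is a polynomial in $h$ of degree at most $m$. Every positive integer $k$ equals $h(\lambda)$ for some real $\lambda$. Proposition 3.1 thus gives the assertion for $Z_k(s,V)$ when $V$ is finite.

As $V\uparrow\mathbb Z$, these polynomials converge at every positive integer $k$. Their degrees are at most $n$, so by Lagrange interpolation the limit is a polynomial of degree at most $n$. ∎

## 4 The exact formula

For $h>0$, and with $\theta$ as in (1.1), put
$$\Phi(h,s)=\frac1{6hs}\left(\frac{\cosh(\sqrt{8h+1}\,\theta)}{\cosh\theta}-1\right).$$

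**Theorem 4.1.** *For every integer $k\ge1$ and every $0<s<1$, we have $Z_k(s)=\Phi(k,s)$.*

By (2.5) and (2.6), this gives the formulas in results 1 and 4.

### 4.1 Triangular numbers

**Lemma 4.2.** *Let $\lambda\ge1$ be an integer. For all sufficiently small $s>0$,*
$$\frac{Z_{h(\lambda+1)}(s)}{Z_{h(\lambda)}(s)}=\frac{\lambda}{\lambda+2}\,\frac{\sinh((\lambda+2)\theta)}{\sinh(\lambda\theta)}.$$

**Proof.** By the Cauchy–Schwarz inequality, $\sum_{y\ne0,x}|y(x-y)|^{-1}\le\pi^2/3$. So the absolute row sums of $K_\lambda$ on $\mathbb Z\setminus\{0\}$ are bounded. Choose $s$ so small that those of $wK_\lambda$ are at most $1/2$.

Let $U$ and $V$ be as in Proposition 3.1. That proposition, (3.1) and the rank-one formula give
$$\frac{Z_{h(\lambda+1)}(s,V)}{Z_{h(\lambda)}(s,V)}=1+(\lambda+1)\sum_{y\in U}\frac{u_U(y)}{y^2},\qquad u_U=\sum_{j\ge0}w^{j+1}(K_\lambda|_U)^j\,\mathbf 1 .$$
Let $U\uparrow\mathbb Z\setminus\{0\}$. By dominated convergence,
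$$\frac{Z_{h(\lambda+1)}(s)}{Z_{h(\lambda)}(s)}=1+(\lambda+1)\sum_{y\ne0}\frac{u(y)}{y^2}, \tag{4.1}$$
where $u$ is the unique bounded solution of $(w^{-1}-K_\lambda)u=1$ on $\mathbb Z\setminus\{0\}$. Written out, with $h=h(\lambda)$, this equation is
$$\frac{u(x)}w-\sum_{y\ne0,x}\frac{u(y)}{(x-y)^2}+\lambda\sum_{y\ne0,x}\frac{u(y)}{y(x-y)}+h\,\frac{u(x)}{x^2}=1. \tag{4.2}$$

We solve (4.2) by Fourier series. For $f\in L^2[-\pi,\pi]$ and $x\in\mathbb Z$, put
$$\hat f(x)=\frac{(-1)^x}{2\pi}\int_{-\pi}^{\pi}f(\xi)e^{ix\xi}\,d\xi .$$
This transform takes products to convolutions. The transforms of $\xi^2/2-\pi^2/6$ and of $i\xi$ are $1/x^2$ and $1/x$ for $x\ne0$, and both vanish at $x=0$. For smooth $f$, integration by parts gives
$$\widehat{f'}(x)=\frac{f(\pi)-f(-\pi)}{2\pi}-ix\hat f(x). \tag{4.3}$$

Let $\mu=\pi\coth\theta$. By (1.1), $\mu^2=2/w+\pi^2/3$, and so
$$q(\xi):=\frac1w-\Bigl(\frac{\xi^2}2-\frac{\pi^2}6\Bigr)=\frac{\mu^2-\xi^2}2 .$$
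Now take the even function
$$f(\xi)=(\mu+\xi)^{\lambda+1}+(\mu-\xi)^{\lambda+1}.$$
It satisfies
$$qf''+\lambda\xi f'-hf=0. \tag{4.4}$$
Indeed, for the first summand of $f$ the left side equals $h(\mu+\xi)^\lambda[(\mu-\xi)+2\xi-(\mu+\xi)]=0$. The second summand follows by symmetry.

Put $\alpha=f'(\pi)/\pi>0$ and $g(x)=x^2\hat f(x)$. By (4.3), for all $x\in\mathbb Z$,
$$x\hat f(x)=\widehat{if'}(x),\qquad g(x)=\alpha-\widehat{f''}(x).$$
In particular, $g$ is bounded. Substitute $g$ for $u$ on the left of (4.2). Since $g(y)$ and $y\hat f(y)$ vanish at $y=0$, both sums are convolutions on $\mathbb Z$. As $q(\pi)=1/w-\pi^2/3$, the first two terms together equal $\alpha q(\pi)-\widehat{qf''}(x)$. The third equals $-\lambda\widehat{\xi f'}(x)$, and the fourth equals $h\hat f(x)$. By (4.4), the total is the constant $\alpha q(\pi)$. Hence
$$u=\frac g{\alpha q(\pi)}.$$

The periodic extension of $f$ is continuous and has an absolutely convergent Fourier series. Evaluating it at $\pi$ gives $\sum_{y\in\mathbb Z}\hat f(y)=f(\pi)$. So the right side of (4.1) is
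$$1+(\lambda+1)\,\frac{f(\pi)-\hat f(0)}{\alpha q(\pi)}. \tag{4.5}$$
With $a=\mu+\pi$ and $b=\mu-\pi$, we have $a-b=2\pi$ and
$$f(\pi)=a^{\lambda+1}+b^{\lambda+1},\qquad \hat f(0)=\frac{a^{\lambda+2}-b^{\lambda+2}}{\pi(\lambda+2)},\qquad \alpha q(\pi)=\frac{(\lambda+1)\,ab\,(a^\lambda-b^\lambda)}{2\pi}.$$
Using the identity
$$ab(a^\lambda-b^\lambda)+(a-b)(a^{\lambda+1}+b^{\lambda+1})=a^{\lambda+2}-b^{\lambda+2},$$
we find that (4.5) equals
$$\frac\lambda{\lambda+2}\,\frac{a^{\lambda+2}-b^{\lambda+2}}{ab\,(a^\lambda-b^\lambda)}.$$
Since $a/b=e^{2\theta}$, the lemma follows. ∎

### 4.2 Interpolation

**Proof of Theorem 4.1.** Since $8h(\lambda)+1=(2\lambda+1)^2$, we have
$$\Phi(h(\lambda),s)=\frac{2\sinh(\lambda\theta)\sinh((\lambda+1)\theta)}{3\lambda(\lambda+1)\,s\cosh\theta}.$$
These functions satisfy the recursion of Lemma 4.2. Moreover, $\sinh^2\theta=3s/(2-2s)$, so
$$\Phi(1,s)=\frac{2\sinh^2\theta}{3s}=\frac1{1-s}=Z_1(s).$$
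By induction, $Z_k(s)=\Phi(k,s)$ for small $s$ whenever $k$ is a triangular number.

By (1.1), $\theta^2$ is an analytic function of $s$ near $0$, with a simple zero there. Also,
$$\Phi(h,s)=\frac1{6s\cosh\theta}\sum_{j\ge1}\frac{(8h+1)^j-1}{h}\,\frac{\theta^{2j}}{(2j)!}.$$
Thus $\Phi(h,\cdot)$ is analytic at $0$, and each of its Taylor coefficients is a polynomial in $h$. By Corollary 3.3, the corresponding coefficient of $Z_k$ is a polynomial in $k$. The two polynomials agree at every triangular number, so they are equal.

Hence $Z_k(s)=\Phi(k,s)$ near $s=0$ for every $k\ge1$. By (2.5), the power series $Z_k$ converges for $s<1$. Both functions are therefore analytic on $(0,1)$, and they agree throughout this interval. ∎

### 4.3 Asymptotics

**Corollary 4.3.** *As $n\to\infty$,*
$$\mathbf E[L_n]=\frac{(6n)^\beta}{2\,\Gamma(1+\beta)}\bigl(1+O(1/n)\bigr).$$
*For $k\ge1$ and $\lambda=(\sqrt{8k+1}-1)/2$, as $s\uparrow1$,*
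$$\mathrm{Es}_k(s)\sim\frac{6^{\lambda-1}}k\,(1-s)^{k-\lambda}.$$

**Proof.** With $\rho=\tanh\theta$,
$$\frac{\cosh((2\lambda+1)\theta)}{\cosh\theta}=\frac{(1+\rho)^{2\lambda+1}+(1-\rho)^{2\lambda+1}}{2(1-\rho^2)^\lambda}.$$
The right side is even in $\rho$. It is thus an analytic function of $\rho^2=3s/(2+s)$ on $\mathbb C\setminus[1,\infty)$. So $Z_k$ extends analytically to the slit disc $\Omega=\{|s|<2\}\setminus[1,2)$. Since $1-\rho^2=2(1-s)/(2+s)$ and $\lambda\ge1$, we get
$$Z_k(s)=\frac{6^{\lambda-1}}k\,(1-s)^{-\lambda}+O\bigl(|1-s|^{1-\lambda}\bigr)\qquad(s\to1,\ s\in\Omega). \tag{4.6}$$
With (2.5), this proves the second statement.

For the first, take $k=2$, so that $\lambda=1+\beta$. We use the transfer theorem of Flajolet and Odlyzko [FO]: if a function is analytic in $\Omega$ and is $O(|1-s|^{-\beta})$ as $s\to1$ in $\Omega$, then its $n$th Taylor coefficient is $O(n^{\beta-1})$. This applies to the remainder in (4.6). The $n$th coefficient of $(1-s)^{-1-\beta}$ is $n^\beta/\Gamma(1+\beta)+O(n^{\beta-1})$. Now use (2.6). ∎

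## 5 Exit from an interval

Let $M_R$ be the number of vertices of $\operatorname{LE}(S[0,\tau_R])$.

**Theorem 5.1 (Growth exponent).** *For all integers $R\ge3$,*
$$cR^\beta\le\mathbf E[M_R]\le CR^\beta(\log R)^C.$$
*In particular, $\log\mathbf E[M_R]/\log R\to(\sqrt{17}-3)/2$ as $R\to\infty$.*

Although $\tau_R$ is of order $R$, the length $L_n$ is not monotone in $n$, so this does not follow directly from Corollary 4.3. We compare the two stopping rules by means of stars, treating the paths and the loops separately.

### 5.1 Two estimates

Every step has probability at least $c/r$ of being longer than $2r$. Hence, for the walk started at any $x\in I_r$,
$$\mathbf P^x[\tau_r>t]\le e^{-ct/r}. \tag{5.1}$$

Let $\varphi(x)=\min(x^2/r^2,1)$. For $x\in I_r$ and $y\in\mathbb Z$,
$$\varphi(x+y)+\varphi(x-y)-2\varphi(x)\le2\min(y^2/r^2,1).$$
Since $p$ is symmetric, it follows that
$$P\varphi(x)-\varphi(x)\le C/r,\qquad x\in I_r. \tag{5.2}$$
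Optional stopping then gives
$$\mathbf P[\tau_r\le t]\le Ct/r. \tag{5.3}$$

**Lemma 5.2.** *Let $0<s\le1$ and $A\subset\mathbb Z$. Among the paths from $0$ that avoid $A$, let $H$ be the total weight of those that end at their first exit from $I_r$. Let $H'$ be the total weight of those that stay in $I_r$. Then $H\le CH'/r$, where $C$ does not depend on $s$, $A$ or $r$.*

**Proof.** Let $g(x)$ be the weight of the paths counted by $H'$ that end at $x$. Every path counted by $H$, and every path of positive length counted by $H'$, is obtained by adding one step to a path counted by $H'$. Now $\varphi\ge0$, $\varphi(0)=0$, and $\varphi=1$ outside $I_r$. Therefore
$$H+\sum_xg(x)\varphi(x)\le s\sum_xg(x)P\varphi(x).$$
The sums are finite by (5.1), and the lemma follows from (5.2). ∎

Let $m_t(r)$ be the sum of $p_1(\ell)/t$ over the loops of length $t$ that meet $I_r$ and are not contained in $I_{2r}$.

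**Lemma 5.3.** *For all $r,t\ge1$, we have $m_t(r)\le Ct/r^2$. If $t\ge2r$, we also have*
$$m_t(r)\le\frac C{t\log(t/r)}.$$

**Proof.** Let $X=\max_{j\le t}|S_j|$. Let $N_t$ be the number of $x\in\mathbb Z$ for which $x+S[0,t]$ meets $I_r$. Translating each loop so that it starts at $0$, we get
$$t\,m_t(r)\le\mathbf E[N_t;\ S_t=0,\ 2X>r].$$

On the event $2X>r$ we have $N_t\le2X+2r+1\le7X$. For an integer $u\ge1$, apply the strong Markov property at the first time when $|S|\ge u$. By (5.3) and (2.8),
$$\mathbf P[X\ge u,\ S_t=0]\le\frac{Ct}u\cdot\frac{Ct}{u^2}.$$
Summing over dyadic ranges of $X$ gives $t\,m_t(r)\le Ct^2/r^2$, which is the first bound.

For the second, split the loop into two halves. Time reversal and the upper bound in (2.8) give
$$\mathbf E[N_t;\,S_t=0]\le2\,\mathbf E[N_{\lceil t/2\rceil};\,S_t=0]\le\frac Ct\,\mathbf E[N_t].$$
By the lower bound in (2.8), a walk started in $I_r$ makes on average at least
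$$\sum_{j=r+1}^t\frac{cr}j\ge c\,r\log(t/r)$$
visits to $I_r$ within $t$ steps. On the other hand, the mean number of visits to $I_r$ by time $2t$, summed over all starting points, is $(2t+1)(2r+1)$. The strong Markov property at the first visit therefore gives
$$\mathbf E[N_t]=\sum_x\mathbf P^x\bigl[S[0,t]\cap I_r\ne\emptyset\bigr]\le\frac{Ct}{\log(t/r)}.$$
This proves the second bound. ∎

### 5.2 Proof of Theorem 5.1

**Lower bound.** Let $r=\lfloor R/4\rfloor$ and $s=1-a/r$, where $a$ is a large constant. It is enough to consider $R$ so large that $r>2a$.

We first bound the contribution to $Z_2(s)$ of the stars with $\gamma_2\not\subset I_r$. Fix $\gamma_1$, and use (2.4) to write the sum over $\gamma_2$ as a sum over paths from $0$ that avoid $\gamma_1$. Each relevant path leaves $I_r$. Cut it at its first exit. The possible continuations have total weight at most $1/(1-s)=r/a$. By Lemma 5.2, the relevant paths thus carry at most a fraction $C/a$ of the weight of all paths from $0$ that avoid $\gamma_1$.

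These stars therefore contribute at most $(C/a)Z_2(s)$. The definition of $Z_2$ is symmetric in the two paths, so the same holds for the stars with $\gamma_1\not\subset I_r$. Fix $a$ so large that the stars contained in $I_r$ contribute at least $Z_2(s)/2$.

For $A\subset I_r$, (2.1) and Lemma 5.3 give
$$\frac{F_{\mathbb Z}(A)}{F_{I_{2r}}(A)}\le\exp\Bigl(\sum_{t\ge1}s^tm_t(r)\Bigr)\le\exp(C/a^2).$$
Together with (2.7) and (4.6), this shows that
$$\sum_{n\ge0}\mathbf E[L_n;\,n<\tau_R]\ge Z_2(s,I_{2r})\ge cZ_2(s)\ge cR^{1+\beta}.$$
Given $S[0,n]$ with $n<\tau_R$, the next step leaves $I_R$ with probability at least $c/R$. In that case $M_R=L_n+1$. Summing over $n$ gives $\mathbf E[M_R]\ge cR^\beta$.

**Upper bound.** Now take $s=1$ and $V=I_R$, and write $\Lambda=\operatorname{LE}(S[0,\tau_R])$. Fix $z\in V$ with
$$r:=\min(|z|-1,\ R-|z|)\ge1 .$$
Then $B=z+I_r$ is contained in $V\setminus\{0\}$. We will prove that
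$$\mathbf P[z\in\Lambda]\le Cr^{\beta-1}(\log R)^C. \tag{5.4}$$

By (2.2),
$$\mathbf P[z\in\Lambda]=\sum_{\gamma_1,\gamma_2}p_1(\gamma_1)p_1(\gamma_2)\,F_V\bigl((\gamma_1\cup\gamma_2)\cap V\bigr). \tag{5.5}$$
Here $\gamma_1$ and $\gamma_2$ are self-avoiding paths from $z$ that meet only at $z$. The first lies in $V$ and ends at $0$. The second ends at its first exit from $V$.

For $z\in A\subset V$, let $e(A)$ be the probability that the walk from $z$, stopped on leaving $B$, avoids $A$. By Lemma 5.2 and (2.4),
$$e(A)\le\frac Cr\sum_\eta p_1(\eta)\,\frac{F_V(A\cup\eta)}{F_V(A)}, \tag{5.6}$$
where $\eta$ runs over the self-avoiding paths in $B$ from $z$ that avoid $A$.

Fix $\gamma_1$ in (5.5). By (2.4), the sum over $\gamma_2$ equals $p_1(\gamma_1)F_V(\gamma_1)$ times the probability that the walk from $z$ avoids $\gamma_1$ until it leaves $V$. This probability is at most $e(\gamma_1)$. By (5.6), we may therefore replace $\gamma_2$ by a path $\eta_2\subset B$ with a free endpoint, at the cost of a factor $C/r$.

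Next fix $\eta_2$. The sum over $\gamma_1$ equals $p_1(\eta_2)F_V(\eta_2)$ times the total weight of the paths in $V$ from $z$ to $0$ that avoid $\eta_2$. Such a path must leave $B$ before it visits $0$. So this total weight is at most
$$e(\eta_2)\sum_{t\ge0}\mathbf P[S_t=0,\ t<\tau_R]\le C\,e(\eta_2)\log R,$$
where we used (2.8) for $1\le t\le R^2$ and (5.1) for $t>R^2$. A second application of (5.6) gives
$$\mathbf P[z\in\Lambda]\le\frac{C\log R}{r^2}\sum_{\eta_1,\eta_2}p_1(\eta_1)p_1(\eta_2)\,F_V(\eta_1\cup\eta_2). \tag{5.7}$$
The sum is over pairs of self-avoiding paths in $B$ from $z$ that meet only at $z$.

We now remove the large loops. For $A\subset B$, (2.1), (5.1) and Lemma 5.3 give
$$\log\frac{F_V(A)}{F_{z+I_{2r}}(A)}\le\sum_{t\le R^2}m_t(r)+\sum_{t>R^2}\frac{2R+1}t\,e^{-ct/R}\le C+C\log\log R.$$
So the sum in (5.7) is at most $C(\log R)^CZ_2(1,I_{2r})$.

To bound $Z_2(1,I_{2r})$, split the sum in (2.7) at $n=b\,r\log R$, where $b$ is a large constant. Use $\mathbf E[L_n]\le C(n+1)^\beta$ for smaller $n$. Use $L_n\le n+1$ and (5.1) for larger $n$. This gives
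$$Z_2(1,I_{2r})\le C(r\log R)^{1+\beta},$$
and (5.4) follows.

Each value of $r\in\{1,\dots,R\}$ arises from at most four points $z$. The only other possible vertices of $\Lambda$ are $0$, $\pm1$, $\pm R$ and its endpoint. Summing (5.4) over $z$ completes the proof. ∎

## 6 Remarks

The formulas can be checked by hand at low orders.

- Expanding Theorem 4.1 with $k=2$ gives
$$\mathbf E[L_0]=1,\qquad\mathbf E[L_1]=2,\qquad\mathbf E[L_2]=\frac{13}5,\qquad\mathbf E[L_3]=\frac{22}7.$$
Direct enumeration gives the same values, using $\mathbf P[S_2=0]=1/5$ and $\mathbf P[S_3=0]=2/35$.

- For $k=3$ the formula reduces to $\mathrm{Es}_3(s)=1-s^2$. At order $s^2$ there are five ways for the event to fail: the second or third walk returns to $0$ in two steps, or two of the three walks make the same first step. Each contributes $s^2/5$.

Two questions are not settled here.

- Lemma 3.2 uses the exact form of the kernel $1/(x-y)^2$. We expect the exponent $\beta$ to be the same for every symmetric step distribution asymptotic to a positive multiple of $1/x^2$, but our argument does not show this.

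- We expect that the logarithmic factor in Theorem 5.1 can be removed, and that $M_R/R^\beta$ converges in law. Our results on the length concern its mean only.
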